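# Calabi–Yau manifolds fibered in abelian varieties over a curve.

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

By a *Calabi–Yau manifold* we mean a simply connected smooth complex projective variety $X$ of dimension $N\ge 3$, with trivial canonical bundle, such that $H^p(\mathcal O_X)=0$ for $0<p<N$. A *fibration* is a surjective morphism $f\colon X\to B$ with connected fibers, where $B$ is normal and projective of dimension $n$, with $0<n<N$. Its generic fiber $F$ has trivial canonical bundle. We are concerned with the case in which $F$ is an abelian variety or, more generally, has positive irregularity $q(F):=h^1(\mathcal O_F)$.

For an irreducible symplectic manifold the dimension of the fibers is prescribed: Matsushita [Ma1] proved that $N=2n$. Calabi–Yau manifolds obey no such rule. Many are fibered in elliptic curves, while Schoen's threefolds [Sc] are fibered in abelian surfaces over $\mathbb P^1$ (see Oguiso [O] for fibered threefolds in general). Similarly, Saccà's compactified Jacobians of linear systems on Enriques surfaces [Sa] have trivial canonical bundle and dimension $2n+1$, and are fibered in abelian varieties over $\mathbb P^n$. Calabi–Yau manifolds of given dimension with an abelian fibration are birationally bounded [EFGMS]. We ask whether the base bounds the dimension:

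$$\text{if $F$ is an abelian variety, is } N\le 2n+1\,? \tag{1.1}$$

To our knowledge the literature contains no answer, even for $n=1$. We settle that case.

**(1.2) Theorem.** *A Calabi–Yau manifold which is fibered in abelian varieties over a curve has dimension $3$. Equivalently, a Calabi–Yau manifold of dimension at least $4$ contains no abelian variety of codimension one.*

Nothing is assumed about the singular fibers or the existence of sections. The main difficulty comes from multiple fibers. These do not occur in codimension one for Lagrangian fibrations [KV], but they do occur on Calabi–Yau threefolds [BN]. The closest earlier work that we know is that of Kim, Oguiso and Shinder [KOS], who find obstructions to multiple fibers in both settings. Our argument allows multiple fibers.

Theorem (1.2) follows from a bound on the irregularity. Let $f\colon X\to\mathbb P^n$ be a fibration, let $\Gamma\subset\mathbb P^n$ be a prime divisor, and write $f^*\Gamma=\sum a_jE_j$ with $E_j$ distinct prime divisors. Put $m(\Gamma):=\gcd(a_j)$. We call $\Gamma$ *multiple* if $m(\Gamma)>1$. We call $f$ *ordinary* if for every $\Gamma$ there is a $j$ such that $f(E_j)=\Gamma$ and $a_j=m(\Gamma)$.

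**(1.3) Theorem.** *Let $X$ be a Calabi–Yau manifold and $f\colon X\to\mathbb P^n$ a fibration, with generic fiber $F$. Assume that*

1. *$f$ is ordinary;*
2. *for some choice of homogeneous coordinates, every multiple divisor is a coordinate hyperplane.*

*Then $q(F)\le n+1$. If $\dim X$ is even, then $q(F)\le n$.*

We will see that (1) holds if $f$ is equidimensional and $F$ is an abelian variety, and that (2) holds if $n=1$. For $n\ge2$ we thus answer (1.1) only under the hypotheses of (1.3), and the general question remains open. Smoothness of $X$ is essential, see (5.3.2).

The proof runs as follows. In §2 we take roots of the multiple divisors and replace $f$ by a $\mathbb C^*$-equivariant map $\varphi\colon Y\to\mathbb C^{n+1}\setminus\{0\}$, where $\mathbb C^*$ acts with suitable weights $w_0,\dots,w_n$. In §3 we show that the sheaves $R^p\varphi_*\mathcal O_Y$ come from free graded modules. The degrees of their generators define a polynomial $P(t)$ of degree $\sum w_i$. Riemann–Roch on $X$ forces all but $n+1$ of its roots to be roots of unity other than $1$. In §4 we identify $\bigoplus R^p\varphi_*\mathcal O_Y$ with an algebra of polyvector fields, and deduce that $1$ is a root of $P$ of multiplicity at least $q(F)$. The two counts are compared in §5. The results needed for that comparison carry a superscript $*$.

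The use of a Kähler class to turn vertical vector fields into sections of $R^1f_*\mathcal O_X$ is taken from Matsushita's work on Lagrangian fibrations [Ma2]. The count of roots of unity is analogous to the restrictions on the degrees and weights of a smooth weighted complete intersection, see [PST].

### Notation

We set $d:=N-n$ and $g:=q(F)$. Since $X$ is simply connected, $\operatorname{Pic}(X)$ is torsion-free. Contraction is denoted by $\iota$. If $M$ is a graded module, $M_k$ is its piece of degree $k$, and $S(-a)$ is the free $S$-module with one generator, of degree $a$. In §§2–4 the hypotheses of (1.3) are in force, and $z_0,\dots,z_n$ are coordinates as in Item (2).

## 2. Construction of $Y$.

### 2.1. A root of $f^*\mathcal O(1)$

Let $m_i:=m(\{z_i=0\})$, and write $f^*\{z_i=0\}=m_iD_i$.

**(2.1.1) Lemma.** *The integers $m_0,\dots,m_n$ are pairwise coprime.*

*Proof.* Suppose that $e$ divides $m_i$ and $m_j$, where $i\ne j$. The divisor $(m_i/e)D_i-(m_j/e)D_j$ is torsion in $\operatorname{Pic}(X)$, hence principal. Thus $z_i/z_j$ is an $e$-th power in $\mathbb C(X)$. Since $f$ has connected fibers, $\mathbb C(\mathbb P^n)$ is algebraically closed in $\mathbb C(X)$, and therefore $e=1$. ∎

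Set
$$m:=\prod_i m_i,\qquad w_i:=m/m_i,\qquad w:=\sum_i w_i.$$
By the lemma there are integers $b_i$ with $\sum b_iw_i=1$. Let $L:=\mathcal O_X(\sum b_iD_i)$. Then $L^m\cong f^*\mathcal O(1)$, so $L$ is semiample. The line bundles $L^{w_i}$ and $\mathcal O_X(D_i)$ have isomorphic $m_i$-th powers, hence they are isomorphic. Thus we may choose
$$s_i\in H^0(X,L^{w_i})\quad\text{with}\quad s_i^{m_i}=f^*z_i. \tag{2.1.2}$$

### 2.2. The map $\varphi$

Let $\pi\colon Y:=\operatorname{Spec}_X\bigoplus_{k\in\mathbb Z}L^k\to X$ be the $\mathbb C^*$-bundle associated to $L$. Then
$$H^j(Y,\mathcal O_Y)=\bigoplus_{k\in\mathbb Z}H^j(X,L^k). \tag{2.2.1}$$
A holomorphic volume form on $X$ and the invariant form on $\mathbb C^*$ give a $\mathbb C^*$-invariant volume form $\Omega$ on $Y$. We use it to identify $\omega_Y$ with $\mathcal O_Y$.

Let $S:=\mathbb C[x_0,\dots,x_n]$ with $\deg x_i=w_i$, let $\mathfrak m:=(x_0,\dots,x_n)$, and let $U:=\mathbb C^{n+1}\setminus\{0\}$. The $s_i$ are functions on $Y$ without common zeroes, and they define an equivariant morphism
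$$\varphi:=(s_0,\dots,s_n)\colon Y\longrightarrow U.$$
Let $Y^{sm}\subset Y$ be the open set on which $\varphi$ is a submersion.

**(2.2.2) Proposition.**

1. *The map $\varphi$ is projective and surjective, with connected fibers. Its generic fiber is isomorphic to a generic fiber of $f$.*
2. *The complement of the open set $\varphi(Y^{sm})$ has codimension at least $2$ in $U$.*

*Proof.* Let $U'$ be a second copy of $\mathbb C^{n+1}\setminus\{0\}$, with coordinates $z_i$, and let $U\to U'$ be the finite map $z_i=x_i^{m_i}$. The $\mathbb C^*$-bundle associated to $L^m$ is $X\times_{\mathbb P^n}U'$, and $Y$ is finite over it. Hence $Y\to U'$ is projective, and so is $\varphi$.

Let $T\subset\mathbb P^n$ be the complement of the coordinate hyperplanes. We claim that
$$(\mathbb C^*)^{n+1}\longrightarrow T\times\mathbb C^*,\qquad x\longmapsto\Big([x_0^{m_0},\dots,x_n^{m_n}],\ \prod x_i^{b_i}\Big)$$
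is an isomorphism of tori. Indeed, if all the $x_i^{m_i}$ are equal, then by (2.1.1) there is a $\lambda$ such that $x_i=\lambda^{w_i}$ for all $i$, and then $\prod x_i^{b_i}=\lambda$. So the kernel is trivial. Moreover $\prod s_i^{b_i}$ trivializes $L$ over $f^{-1}(T)$. Thus over $(\mathbb C^*)^{n+1}$ the map $\varphi$ is identified with
$$f\times\mathrm{id}\colon f^{-1}(T)\times\mathbb C^*\longrightarrow T\times\mathbb C^*. \tag{2.2.3}$$
This proves Item (1).

Let $\Delta\subset U$ be a prime divisor. We claim that $\varphi^*\Delta$ has a component of multiplicity one which dominates $\Delta$. If $\Delta$ meets the torus, this follows from (2.2.3), because $f$ is ordinary and has no multiple divisors meeting $T$. If $\Delta=\{x_i=0\}$, then $\varphi^*\Delta=\pi^*D_i$. Since $f$ is ordinary, $D_i$ has a component $E$ of multiplicity one dominating $\{z_i=0\}$. The image of $\pi^{-1}E$ in $U'$ has dimension $n$, so $\pi^{-1}E$ dominates $\Delta$. This proves the claim.

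By generic smoothness, $\varphi$ is a submersion at the generic point of such a component. This gives Item (2). ∎

## 3. An application of Kollár's theorems.

Let $R^p:=R^p\varphi_*\mathcal O_Y=R^p\varphi_*\omega_Y$. These are $\mathbb C^*$-equivariant sheaves on $U$, so their cohomology groups are graded $S$-modules. We put $M^p:=H^0(U,R^p)$. We use the following results of Kollár.

* **(a)** For a projective surjective morphism $\varphi\colon Y\to U$ of smooth quasi-projective varieties, the sheaves $R^p\varphi_*\omega_Y$ are torsion-free. In particular they vanish for $p>\dim Y-\dim U$ [K1, Th. 2.1].
* **(b)** In the same situation, $R\varphi_*\omega_Y\cong\bigoplus_pR^p\varphi_*\omega_Y[-p]$ [K2, Th. 3.1].
* **(c)** Let $L$ be a semiample line bundle on a smooth projective variety $X$, and let $0\neq s\in H^0(L^j)$, $j\ge1$. Then multiplication by $s$ is injective on $H^p(X,\omega_X\otimes L^k)$ for all $p$ and all $k\ge1$ [K1, Th. 2.2].

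Statements (a) and (b) are proved there for projective varieties; our case follows by compactifying.

### 3.1. The modules $M^p$ are free

**(3.1.1) Lemma.** *The sheaves $R^p$ are locally free. We have $R^0=\mathcal O_U$ and, equivariantly, $R^d\cong\omega_U$. Cup product $R^p\otimes R^{d-p}\to R^d$ is a perfect pairing.*

*Proof.* Grothendieck duality gives
$$R\mathcal Hom(R\varphi_*\mathcal O_Y,\omega_U)\cong R\varphi_*\mathcal O_Y[d].$$
By (b), the sheaf $\mathcal Ext^i(R^p,\omega_U)$ is therefore a direct summand of $R^{d-p+i}$. For $i>0$ it is a torsion sheaf, so it vanishes by (a). Since $U$ is smooth, $R^p$ is locally free.

Duality now says that cup product followed by the trace $R^d\to\omega_U$ is a perfect pairing. By (2.2.2) we have $R^0=\mathcal O_U$, and hence the trace is an isomorphism. ∎

**(3.1.2) Lemma.**

1. *If $i\ge1$ and $k\ge1$, then $H^i(U,R^p)_k=0$. Hence $H^p(X,L^k)=M^p_k$ for $k\ge1$.*
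2. *$H^i(U,R^p)_0=0$, unless $(i,p)=(0,0)$ or $(i,p)=(n,d)$.*

*Proof.* By (b) the Leray spectral sequence of $\varphi$ degenerates. Thus $H^j(Y,\mathcal O_Y)$ has a filtration by graded $S$-submodules with quotients $H^i(U,R^{j-i})$.

The open set $\{x_0\ne0\}$ is affine, so for $i\ge1$ each element of $H^i(U,R^p)$ is killed by a power of $x_0$. The same is then true of each element of the kernel of $H^j(Y,\mathcal O_Y)\to M^j$. By (2.2.1) and (c), this kernel vanishes in degrees $k\ge1$. This proves Item (1).

The group $H^i(U,R^p)_0$ is a subquotient of $H^{i+p}(X,\mathcal O_X)$, and it vanishes if $i>n$ or $p>d$. Since $X$ is Calabi–Yau, Item (2) follows. ∎

**(3.1.3) Proposition.** *We have $M^0=S$ and $M^d\cong S(-w)$. For $0<p<d$,*
$$M^p\cong\bigoplus_jS(-a_{pj}),\qquad 0<a_{pj}<w.$$

*Proof.* The first sentence follows from (3.1.1), because $dx_0\wedge\dots\wedge dx_n$ has degree $w$.

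Each $M^p$ is a finitely generated reflexive graded $S$-module, and $H^i(U,R^p)=H^{i+1}_{\mathfrak m}(M^p)$ for $i\ge1$. Let $0<i<n$. Graded local duality and (3.1.1) give
$$\big(H^i(U,R^p)_k\big)^\vee\cong H^{n-i}(U,R^{d-p})_{-k}.$$
By (3.1.2) the left-hand side vanishes for $k\ge0$, and the right-hand side vanishes for $k\le0$. Hence $M^p$ has depth $n+1$, and so it is free (this is Horrocks' criterion [H]). Write $M^p\cong\bigoplus_jS(-a_{pj})$.

A summand $S(-a)$ of $M^p$ gives a non-zero element of $H^n(U,R^p)$ of degree $a-w$. If $p<d$, then (3.1.2) forces $a<w$. By (3.1.1), $S(-(w-a))$ is a summand of $M^{d-p}$. Hence if $p>0$ we also get $w-a<w$, that is $a>0$. ∎

### 3.2. The polynomial $P$

Consider the finite-dimensional bigraded algebra
$$W:=\bigoplus_pW^p,\qquad W^p:=M^p/\mathfrak mM^p,$$
and put
$$P(t):=\sum_{p,k}(-1)^p\dim(W^p_k)\,t^k.$$
By (3.1.3),
$$P(0)=1,\quad\text{and the leading term of $P$ is }(-1)^dt^w. \tag*{(3.2.1)*}$$

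**(3.2.2)\* Proposition.** *The rational function*
$$\Phi(t):=\frac{P(t)}{\prod_{i=0}^n(1-t^{w_i})}$$
*has no poles in $\mathbb C\setminus\{1\}$.*

*Proof.* Since the $M^p$ are free, $\Phi$ is the alternating sum of their Hilbert series. By (3.1.2) and (3.1.3),
$$\Phi(t)=1+\sum_{k\ge1}\chi(X,L^k)\,t^k.$$
As $L$ is a line bundle, $\chi(X,L^k)$ is a polynomial in $k$. Hence the right-hand side is a polynomial divided by a power of $1-t$. ∎

## 4. Analysis of the algebra $W$.

In this section we work in the classical topology. Since $\varphi$ is projective, the analytic higher direct images are the analytifications of the $R^p$, and we denote them by the same symbols.

### 4.1. Vertical polyvector fields

A holomorphic section $v$ of $\bigwedge^pT_Y$ is *vertical* if $\iota_{ds_i}v=0$ for all $i$. On $Y^{sm}$ this means that $v$ is a section of $\bigwedge^pT_{Y/U}$. For $V\subset U$ open, let $\mathcal T^p(V)$ be the space of vertical holomorphic sections of $\bigwedge^pT_Y$ over $\varphi^{-1}V$. Wedge product makes $\mathcal T:=\bigoplus\mathcal T^p$ a sheaf of graded $\mathcal O_U$-algebras.

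Let $\kappa_X$ be a Kähler form on $X$. Since $\varphi$ is an immersion on the fibers of $\pi$, the form
$$\kappa:=\pi^*\kappa_X+\sqrt{-1}\sum_i ds_i\wedge d\bar s_i$$
is a Kähler form on $Y$. The map $v\mapsto\iota_v\kappa$ extends multiplicatively to a map $c$ from $p$-vectors to $(0,p)$-forms. If $v$ is holomorphic, then $c(v)$ is $\bar\partial$-closed. Thus we get a homomorphism of graded $\mathcal O_U$-algebras
$$c\colon\mathcal T\longrightarrow\bigoplus_pR^p.$$
Linear algebra gives the pointwise identity
$$\kappa^p\wedge\iota_v\Omega=\pm\,p!\;\Omega\wedge c(v), \tag{4.1.1}$$
where the sign depends only on $p$ and on the dimension.

We need the following theorem of Takegoshi [T, Th. 4.3, Th. 5.2]; see also [MT].

* **(d)** Let $\varphi\colon Y\to U$ be a proper surjective holomorphic map with connected fibers, from a Kähler manifold $(Y,\kappa)$ to a complex manifold. Locally on $U$, every section of $R^p\varphi_*\omega_Y$ is the class of $\kappa^p\wedge\sigma$. Here $\sigma$ is a holomorphic form of degree $\dim Y-p$, defined on the whole inverse image, such that $\varphi^*\theta\wedge\sigma=0$ for all holomorphic $1$-forms $\theta$ on the base.

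**(4.1.2) Proposition.** *The map $c$ is an isomorphism. If $x$ is a regular value of $\varphi$ and $F_x:=\varphi^{-1}(x)$, then restriction identifies the fiber of $\mathcal T^p$ at $x$ with $H^0(F_x,\bigwedge^pT_{F_x})$.*

*Proof.* Let $\sigma$ be as in (d), and write $\sigma=\iota_v\Omega$. The conditions $ds_i\wedge\sigma=0$ say that $v$ is vertical. By (4.1.1), $c$ is surjective.

On the smooth fiber $F_x$, the form $\kappa$ defines in the same way a map
$$c_x\colon H^0(F_x,\textstyle\bigwedge^pT_{F_x})\longrightarrow H^p(F_x,\mathcal O),$$
compatible with $c$. The canonical bundle of $F_x$ is trivial. By (4.1.1) on $F_x$, the map $c_x$ is a non-zero multiple of the Lefschetz map $H^{d-p,0}(F_x)\to H^{d,p}(F_x)$, and so it is an isomorphism. Hence a section of $\ker c$ vanishes on every smooth fiber, and is zero.

The last statement follows, because $R^p$ commutes with base change over the regular values. ∎

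Define $\tau\in\mathcal T^d(U)$ by
$$\iota_\tau\Omega=ds_0\wedge\dots\wedge ds_n.$$
As a polyvector field, $\tau$ is non-zero exactly on $Y^{sm}$. By (3.1.1) and (4.1.2) the sheaf $\mathcal T^d$ is invertible. Its section $\tau$ has no zeroes on $\varphi(Y^{sm})$, so by (2.2.2) it has no zeroes at all. Applying (3.1.1) again, we get that
$$\wedge\colon\mathcal T^p\otimes\mathcal T^{d-p}\longrightarrow\mathcal O_U\cdot\tau\quad\text{is a perfect pairing.} \tag{4.1.3}$$

### 4.2. Extension across the singular fibers

The complement of $Y^{sm}$ may contain divisors, since the fibers of $\varphi$ may have non-reduced components. Nevertheless the following holds.

**(4.2.1) Lemma.** *Let $V\subset U$ be open, and let $v$ be a holomorphic section of $\bigwedge^pT_{Y/U}$ on $Y^{sm}\cap\varphi^{-1}V$. Then $v$ extends to an element of $\mathcal T^p(V)$.*

*Proof.* An extension is unique, so we may assume that $\mathcal T^{d-p}$ has a basis $u_1,\dots,u_r$ on $V$. Write $v\wedge u_j=h_j\tau$, with $h_j$ holomorphic on $Y^{sm}\cap\varphi^{-1}V$.

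The smooth fibers are compact and connected. Hence, over the set of regular values, $h_j$ is the pull-back of a holomorphic function $k_j$. Every point of $V\cap\varphi(Y^{sm})$ has a neighborhood on which $Y^{sm}\to U$ has a holomorphic section, and composing $h_j$ with this section extends $k_j$. Thus $k_j$ is holomorphic on $V\cap\varphi(Y^{sm})$. By (2.2.2) and Hartogs' theorem it extends to $V$.

By (4.1.3) there is a $v'\in\mathcal T^p(V)$ with $v'\wedge u_j=k_j\tau$ for all $j$. On a smooth fiber $F_x$, the difference $v-v'$ is an element of $H^0(F_x,\bigwedge^pT_{F_x})$ which pairs to zero with every $u_j$. By (4.1.2) and (4.1.3) it vanishes. The smooth fibers are dense, so $v=v'$. ∎

### 4.3. The order of $P$ at $1$

**(4.3.1)\* Proposition.** *The polynomial $P(t)$ is divisible by $(1-t)^g$.*

*Proof.* The free module $M^1$ has rank $g$. Let $e_1,\dots,e_g$ be a homogeneous basis, of degrees $a_1,\dots,a_g$, and let $\xi_i\in\mathcal T^1(U)$ be the vector field with $c(\xi_i)=e_i$. By (4.1.3) there are $u_1,\dots,u_g\in\mathcal T^{d-1}(U)$ such that $\xi_i\wedge u_j=\delta_{ij}\tau$.

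On $Y^{sm}$ the section $\tau$ generates $\bigwedge^dT_{Y/U}$. Hence the formula
$$\xi\wedge u_j=\alpha_j(\xi)\,\tau,\qquad \xi\in T_{Y/U},$$
defines relative holomorphic $1$-forms $\alpha_j$ on $Y^{sm}$, and $\alpha_j(\xi_i)=\delta_{ij}$. By (4.2.1), contraction with $\alpha_j$ is a well-defined $\mathcal O_U$-linear map $\mathcal T^p\to\mathcal T^{p-1}$.

Let $\partial_j$ be the corresponding endomorphism of $\bigoplus R^p$, and let $e_i$ also denote left multiplication by $e_i$. Then
$$e_ie_j+e_je_i=0,\qquad\partial_i\partial_j+\partial_j\partial_i=0,\qquad\partial_je_i+e_i\partial_j=\delta_{ij}. \tag{4.3.2}$$
In a basis of the free module $\bigoplus M^p$, each $\partial_j$ is a matrix of holomorphic functions on $U$. Since $n+1\ge2$, these functions extend to the origin. Evaluating there, we get endomorphisms of $W$ which satisfy (4.3.2).

These relations define the Clifford algebra of a hyperbolic quadratic space of dimension $2g$. It is a matrix algebra, whose simple module is the exterior algebra $\Lambda:=\bigwedge(e_1,\dots,e_g)$. Hence $W$ is a free $\Lambda$-module.

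Multiplication by $e_i$ on $W$ is homogeneous of bidegree $(1,a_i)$. Lift a bihomogeneous basis of $W/(e_1,\dots,e_g)W$ to bihomogeneous elements of $W$. These generate $W$ by Nakayama's lemma, and they form a $\Lambda$-basis by a dimension count. Therefore
$$P(t)=C(t)\prod_{i=1}^g(1-t^{a_i})$$
for some polynomial $C(t)$. ∎

## 5. Proof of Theorems (1.2) and (1.3).

### 5.1. Proof of Theorem (1.3)

Suppose that $g\ge n+1$. The denominator of $\Phi$ vanishes to order $n+1$ at $t=1$, so by (4.3.1) $\Phi$ is regular there. By (3.2.2) it has no other pole in $\mathbb C$. By (3.2.1) it is bounded at infinity, and $\Phi(0)=1$. Hence $\Phi$ is the constant $1$, that is
$$P(t)=\prod_{i=0}^n(1-t^{w_i}).$$
By (4.3.1) we get $g=n+1$. Comparing leading coefficients we get $(-1)^d=(-1)^{n+1}$, so $N=d+n$ is odd. ∎

### 5.2. Proof of Theorem (1.2)

We check the two hypotheses of (1.3). Both arguments are standard.

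**(5.2.1) Lemma.** *An equidimensional fibration $f\colon X\to\mathbb P^n$ whose generic fiber is an abelian variety is ordinary.*

*Proof.* Every component of $f^*\Gamma$ dominates $\Gamma$. The inverse image of a generic line is smooth, and its fibers over the points of $\Gamma$ have the same multiplicities as $f^*\Gamma$. So it suffices to consider a smooth projective variety fibered in abelian varieties over a curve.

Let $\sum a_jE_j$ be a fiber, let $t$ be a local parameter at the corresponding point, and let $\mu:=\gcd(a_j)$. Put $K_a:=\mathbb C((t^{1/a}))$. The fiber over $\operatorname{Spec}K_1$ is a torsor under an abelian variety $A$.

An arc transverse to $E_j$ at a generic point gives a $K_{a_j}$-point of this torsor. Since $[K_{a_j}:K_\mu]=a_j/\mu$, the class of the torsor in $H^1(K_\mu,A)$ is killed by every $a_j/\mu$. Hence it is zero, and there is a $K_\mu$-point.

By properness this point gives an arc $\gamma$ along which $t$ vanishes to order $\mu$. The $E_j$ are Cartier divisors, so
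$$\mu=\sum_j a_j\operatorname{ord}_\gamma(E_j),$$
where the orders are non-negative integers. Since every $a_j$ is at least $\mu$, one of them equals $\mu$. ∎

**(5.2.2) Lemma.** *A fibration $f\colon X\to\mathbb P^1$ has at most two multiple fibers.*

*Proof.* Suppose there are three, with multiplicities $\mu_1,\mu_2,\mu_3\ge2$. By [F] there is a connected Galois cover $C\to\mathbb P^1$ branched exactly over the three points, with ramification indices $\mu_1,\mu_2,\mu_3$. The normalization of $X\times_{\mathbb P^1}C$ is connected, because the fibers of $f$ are. It is étale over $X$, because a local equation of the $i$-th fiber is a unit times a $\mu_i$-th power. This contradicts $\pi_1(X)=1$. ∎

Now let $X$ be fibered in abelian varieties over a curve. The curve is $\mathbb P^1$, because $H^1(\mathcal O_X)=0$. By the two lemmas, Theorem (1.3) applies and gives $N-1=q(F)\le2$.

Finally, let $A\subset X$ be an abelian variety of codimension one. It moves in a pencil (compare [BD+, §3]). Indeed $\mathcal O_A(A)\cong\mathcal O_A$ by adjunction, and $H^1(\mathcal O_X)=0$, so $|A|$ is a pencil without base points. This pencil defines a fibration with $A$ as a smooth fiber. The other smooth fibers are projective deformations of $A$, hence abelian varieties. Thus $N=3$. ∎

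### 5.3. Sharpness

**(5.3.1) Remark.** For $n=1$ both bounds of (1.3) are attained. Schoen's threefolds [Sc] have $q(F)=2$.

For the second bound, let $Z_1\to\mathbb P^1$ be a rational elliptic surface with a section. Let $Z_2\to\mathbb P^1$ be the blow-up of $\mathbb P^k$, $k\ge3$, along the base locus of a generic pencil of hypersurfaces of degree $k+1$. Choose the two maps with disjoint sets of critical values. Then $X:=Z_1\times_{\mathbb P^1}Z_2$ is a smooth anticanonical divisor in the rational variety $Z_1\times Z_2$. Hence $\omega_X$ is trivial and $H^p(\mathcal O_X)=0$ for $0<p<k+1$.

The map $X\to Z_1$ has a section and simply connected generic fiber, so $\pi_1(X)=1$. The generic fiber of $X\to\mathbb P^1$ has irregularity $1$. Thus $q(F)=1$ occurs in every dimension $N\ge4$.

**(5.3.2) Remark.** Isolated terminal singularities already destroy the bound. Give $x_0,x_1$ the weights $1,2$. Let $Y\to\mathbb C^2\setminus\{0\}$ be the fiber product of three families of plane cubics
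$$v_j^2=u_j^3+A_j(x)u_j+B_j(x),\qquad j=1,2,3,$$
where $A_j$ and $B_j$ are generic of weighted degrees $4$ and $6$. Then $Y$ is smooth, and $\mathbb C^*$ acts on it, with weights $2,3$ on $u_j,v_j$. The volume form $dx_0\wedge dx_1\wedge\bigwedge_j du_j/v_j$ is invariant.

The quotient $X_0:=Y/\mathbb C^*$ is a projective fourfold with trivial canonical sheaf, fibered in abelian threefolds over $\mathbb P^1$. Its only singularities are $64$ points of type $\mathbb C^4/\pm1$, lying over $x_0=0$. Here $M^p\cong\bigwedge^p\big(S(-1)^3\big)$, which gives $H^p(\mathcal O_{X_0})=0$ for $0<p<4$, and
$$\Phi(t)=\frac{1-t}{1+t}.$$
Thus it is (3.2.2) that fails: on $X_0$ the sheaf $L$ is not invertible.

## References

[BD+] B. Bakker, K. DeVleming, S. Filipazzi, R. Laza, J. Li, R. Svaldi, C. Wang, J. Zhao, *Deformations of fibered Calabi–Yau varieties*, arXiv:2604.14024.

[BN] L. Borisov, H. Nuer, *On (2,4) complete intersection threefolds that contain an Enriques surface*, Math. Z. 284 (2016).

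[EFGMS] P. Engel, S. Filipazzi, F. Greer, M. Mauri, R. Svaldi, *Boundedness of some fibered K-trivial varieties*, preprint (2025).

[F] R. H. Fox, *On Fenchel's conjecture about F-groups*, Mat. Tidsskr. B (1952), 61–65.

[H] G. Horrocks, *Vector bundles on the punctured spectrum of a local ring*, Proc. London Math. Soc. 14 (1964), 689–713.

[K1] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986), 11–42.

[K2] J. Kollár, *Higher direct images of dualizing sheaves II*, Ann. of Math. 124 (1986), 171–202.

[KOS] Y.-J. Kim, K. Oguiso, E. Shinder, *Obstructions for codimension one multiple fibers of Lagrangian and Calabi–Yau fibrations*, arXiv:2608.10102.

[KV] L. Kamenova, M. Verbitsky, *Lagrangian fibrations on hyperkähler manifolds have no multiple fibers in codimension one*, arXiv:2609.14804.

[Ma1] D. Matsushita, *On fibre space structures of a projective irreducible symplectic manifold*, Topology 38 (1999), 79–83.

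[Ma2] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005), 243–259.

[MT] C. Mourougane, S. Takayama, *Extension of twisted Hodge metrics for Kähler morphisms*, J. Differential Geom. 83 (2009), 131–161.

[O] K. Oguiso, *On algebraic fiber space structures on a Calabi–Yau 3-fold*, Internat. J. Math. 4 (1993), 439–465.

[PST] M. Pizzato, T. Sano, L. Tasin, *Effective nonvanishing for Fano weighted complete intersections*, Algebra Number Theory 11 (2017), 2369–2395.

[Sa] G. Saccà, *Relative compactified Jacobians of linear systems on Enriques surfaces*, Trans. Amer. Math. Soc. 371 (2019).

[Sc] C. Schoen, *On fiber products of rational elliptic surfaces with section*, Math. Z. 197 (1988), 177–199.

[T] K. Takegoshi, *Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper Kähler morphisms*, Math. Ann. 303 (1995), 389–416.
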